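\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}

\newenvironment{proof}{\trivlist
\item[\hskip\labelsep{\it Proof}\,:]}{\hfill{$\Box$}\endtrivlist}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\ve{{\varepsilon}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}

\title{Desingularizing Minimal Hypersurfaces in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two minimal hypersurfaces which cross transversally in a real analytic Riemannian manifold of dimension at least four are, near each point of their intersection, a limit of smooth embedded minimal hypersurfaces. No symmetry is assumed, the angle is arbitrary, and the metric is not perturbed.

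More generally, consider a stationary varifold made of minimal hypersurfaces, with integer multiplicities, that meet along a common boundary. By a theorem of White, it can be a limit of smooth minimal hypersurfaces only if the total multiplicity is even. We show that locally this condition is also sufficient, leaving aside one explicit family of tangent cones. The approximating hypersurfaces are modeled on the product of a Karcher saddle tower with a Euclidean space, bent along the common boundary.
\end{abstract}

\section{Introduction.}

In \cite{wh}, White proved that parity survives varifold convergence: if an integral varifold is a limit of smooth properly embedded minimal hypersurfaces, then its associated mod $2$ flat chain has no boundary. Three half planes with a common edge are therefore not such a limit. Two crossing planes are, as one sees by shrinking a singly periodic Scherk surface.

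The problem of desingularization is to do the same for curved sheets. For surfaces in three-manifolds there is a large theory, which began with the gluing constructions of Traizet \cite{tr} and Kapouleas \cite{kap1}. In \cite{kap2}, Kapouleas outlines a desingularization theorem for surfaces without symmetry, and he remarks that it is unclear how to carry the construction to higher dimensions. The higher dimensional examples known to us rely on symmetry. They are products, or invariant hypersurfaces which reduce to surfaces, or the periodic hypersurfaces of Pacard \cite{pa}, which desingularize flat hyperplanes. In this paper we solve the local problem in all higher dimensions.

Let $V$ be a stationary integral $n$-varifold in a Riemannian manifold of dimension $n+1$. We call $o$ a {\em classical singular point} of $V$ (compare \cite{wi}) if near $o$
\[
V=\theta_1|M_1|+\dots+\theta_q|M_q|,\qquad q\ge3 ,
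\]
where the $\theta_i$ are positive integers and the $M_i$ are embedded $C^{1,\alpha}$ hypersurfaces with a common boundary $\Gamma\ni o$, any two of which meet only along $\Gamma$. We call $o$ {\em exceptional} if the tangent cone of $V$ at $o$ is $|P_1|+\theta|P_2|$, where $P_1\ne P_2$ are hyperplanes and $\theta\ge2$.

\begin{theorem}\label{main}
Let $V$ be a stationary integral $n$-varifold, $n\ge3$, in a real analytic Riemannian manifold of dimension $n+1$. Let $o$ be a classical singular point of $V$ which is not exceptional. Then the following are equivalent.
\begin{enumerate}
\item $\theta_1+\dots+\theta_q$ is even.
\item In some neighborhood $O$ of $o$, $V$ is the varifold limit of a sequence of smooth minimal hypersurfaces properly embedded in $O$.
\end{enumerate}
When they hold, the sequence can be chosen to converge smoothly away from $\Gamma$, with $\theta_i$ sheets over $M_i$.
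\end{theorem}

\begin{corollary}\label{cross}
In such a manifold, the union of two transverse minimal hypersurfaces is, near each point of their intersection, a limit of smooth embedded minimal hypersurfaces.
\end{corollary}

\begin{corollary}\label{blow}
In such a manifold, every real analytic submanifold of codimension two is, near each of its points, the curvature blow-up set of a sequence of embedded minimal hypersurfaces of bounded area.
\end{corollary}

To prove Theorem~\ref{main}, we place along $\Gamma$ a saddle tower whose period is of order $\ve$. Its handles follow level sets of a function $\varphi$ on $\Gamma$, which we call the {\em phase}. Two difficulties appear when $n\ge3$. First, $\varphi$ has to solve a partial differential equation, which turns out to be hyperbolic. Second, a saddle tower is unstable, so its product with $\R^{n-2}$ carries bounded Jacobi fields that oscillate along the Euclidean factor. One should therefore not expect the uniform linear estimates on which gluing for surfaces is based.

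We do without such estimates by comparing two exponentials. We construct {\em bent towers} whose mean curvature is $O(e^{-c/\ve})$, by solving the equation exactly for Taylor polynomials along $\Gamma$ of degree comparable to $1/\ve$. We then show that in a ball of radius $\delta$ their Jacobi operator has a right inverse of norm $e^{C\delta/\ve}$. For a small $\delta$, independent of $\ve$, the first exponential wins.

Several of the techniques come from elsewhere. Meeks and Weber \cite{mw} bent a periodic minimal surface of small period, the helicoid, along an analytic curve by solving a Cauchy problem; we also continue the sheets away from $\Gamma$ by a Cauchy problem. The equation for the phase is a case of Whitham's conservation of wave action \cite{whi}. Exponential accuracy by truncation at order $1/\ve$ is familiar from Neishtadt's work on averaging \cite{ne}. Solving a linear equation by duality from a Carleman estimate is classical \cite{ho}.

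Theorem~\ref{main} is local and imposes no boundary condition. It does not give closed examples, and it says nothing about exceptional points, for which there is no saddle tower. The following remains open.

\begin{question}
Is the union of two transverse closed embedded minimal hypersurfaces without Jacobi fields, of dimension at least three, always a limit of closed embedded minimal hypersurfaces?
\end{question}

\section{Saddle towers and the equation of a bent tower.}

Until the last section we assume that $o$ is not exceptional and that $\sum\theta_i=2m$. We list the sheets as $M_1,\dots,M_{2m}$, repeating each according to its multiplicity. Stationarity means that the sheets are minimal and that their unit conormals along $\Gamma$ add up to zero. By Krummel \cite[Theorem 1 and Remark 1]{kr}, the sheets are not all tangent to one hyperplane at $o$, and near $o$ both $\Gamma$ and the sheets are real analytic, up to the boundary.

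Choose analytic Fermi coordinates $(x,y)\in\R^2\times\R^{n-1}$ centered at $o$, so that
\[
\Gamma=\{x=0\},\qquad g(0,y)=dx^2+\gamma(y),\qquad \gamma(0)=I .
\]
Let $e_i\in\R^2$ be the inner conormal of $M_i$ at $o$. Write $\T=\R/2\pi\Z$, and let $(\xi,z)$ be the coordinates of $\R^2\times\T$. The next proposition collects the known facts that we need.

\begin{proposition}\label{tower}
Let $e_1,\dots,e_{2m}$ be unit vectors which span $\R^2$ and have sum zero. Suppose that the list does not consist of vectors $\pm e$ taken once and vectors $\pm e'$ taken $m-1\ge2$ times. Then there is a properly embedded minimal surface $\Sigma\subset\R^2\times\T$ of genus zero, with $2m$ ends and unit normal $\nu$, such that:
\begin{enumerate}
\item The $i$-th end is a graph $\xi=te_i+h_i(t,z)e_i^\perp$, $t\ge t_0$. Here $e_i^\perp\perp e_i$ is the limit of $\nu$, and $h_i=a_i^0+O(e^{-t})$ with all derivatives, for a constant $a_i^0$.
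\item Any two ends are at positive distance.
\item Every bounded Jacobi field on $\Sigma$ is $\nu\cdot E$ for some $E\in\R^3$.
\end{enumerate}
\end{proposition}

The surface $\Sigma$ is Karcher's {\em saddle tower} \cite{kar}; see \cite{mrt,pt} for the full range of directions. Item 2 is the maximum principle at infinity \cite{mr}. Item 3 follows from Cos\'in and Ros \cite[Theorem 4.2]{cr} and is recorded in this form in \cite[Section 4]{csw}. The excluded lists are those of the exceptional points, so we may fix such a $\Sigma$ for our conormals.

The sheets with a given conormal are ordered from left to right, since they are equal or disjoint off $\Gamma$. The ends with that direction are ordered too, and we number both so that the orders agree. Write
\[
M_i=\{(\tau e_i+f_i(\tau,y)e_i^\perp,\,y):\tau\ge0\},\qquad b_i(y)=\partial_\tau f_i(0,y).
\]
Then $f_i(0,y)=0$, $b(0)=0$, and the conormal condition is
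\begin{equation}\label{bal}
\Theta(b(y))=0,\qquad\text{where}\quad \Theta(b)=\sum_i\frac{e_i+b_ie_i^\perp}{\sqrt{1+b_i^2}} .
\end{equation}

Extend $t$ to a smooth nonnegative function on $\Sigma$, and let $\Sigma_T=\{t\le T\}$. Derivatives $\nabla$ and H\"older norms on $\Sigma$ refer to a fixed metric which equals $dt^2+dz^2$ on the ends. Let $\chi_i$ be a cutoff function of $t$, supported in the $i$-th end and equal to $1$ for $t\ge t_0+1$.

Choose a smooth vector field $N$ along $\Sigma$ with $N\cdot\nu>0$ and $N=e_i^\perp$ on the $i$-th end. The map $\Psi(p,r)=p+rN(p)$ is a local diffeomorphism into $\R^2\times\T$ for small $|r|$, and for all $r$ over the ends. Let $X_1,X_2,X_3$ be the pullbacks by $\Psi$ of $\partial_{\xi_1},\partial_{\xi_2},\partial_z$. Given functions $u(p,y)$ and $\varphi(y)$, we define the {\em bent tower}
\begin{equation}\label{bent}
\{(x,y):\ (x/\ve,\ \varphi(y)/\ve)=\Psi(p,u(p,y))\ \text{ for some } p\}.
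\end{equation}

To compute its mean curvature, put $k=d\varphi$, $U=r-u(p,y)$ and
\[
Z_1=X_1,\qquad Z_2=X_2,\qquad Z_{2+j}=k_jX_3+\ve\,\partial_{y_j}\quad(1\le j\le n-1).
\]
With $G=g(\ve\xi,y)$ and $q_a=Z_aU$, define
\[
\ell=\sqrt{\det G}\,\big(G^{ab}q_aq_b\big)^{1/2},\qquad P^a=\frac{\partial \ell}{\partial q_a},\qquad
\cH_\ve(u,k)=\sum_a Z_aP^a\Big|_{r=u}.
\]
Locally, (\ref{bent}) is the zero set of $\ve U$ evaluated at $(\xi,z)=(x/\ve,\varphi/\ve)$, and this function of $(x,y)$ has differential $q$. Hence the mean curvature of the bent tower is $\cH_\ve/(\ve\sqrt{\det G})$. On the $i$-th end we have $U=\xi\cdot e_i^\perp-w$, where $w=h_i+u$ is the total height.

The invariance of $\ell$ under translation in $z$ gives a conservation law. Write $d\xi\,dz=d\mu\,dr$, where $d\mu$ is a measure on $\Sigma$ depending on $r$, and define
\[
\Phi^j_\ve(u,k)=\int_{\Sigma_T}(X_3U)\,P^{2+j}\,d\mu ,
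\]
with everything evaluated at $r=u$. This is a function of $y$.

\begin{lemma}\label{cons}
For $T>t_0$,
\[
\int_{\Sigma_T}\cH_\ve\,X_3U\,d\mu=\ve\sum_j\partial_{y_j}\Phi^j_\ve+\int_{\partial\Sigma_T}(X_3U)\,P^t\,dz ,
\]
where $P^t=e_i\cdot(P^1,P^2)$ on the $i$-th end.
\end{lemma}

\begin{proof}
Since $X_3$ commutes with the $Z_a$ and $X_3G=0$, we have $P^aZ_aX_3U=X_3\ell$. Also $P^aq_a=\ell$. If $\delta$ denotes the Dirac measure, then the terms containing $\delta'(U)$ cancel on the right side of
\[
\delta(U)\,(X_3U)\,Z_aP^a=Z_a\big(\delta(U)(X_3U)P^a\big)-X_3\big(\delta(U)\,\ell\big),
\]
and so this identity holds. Integrate it against $d\xi\,dz$ over $\{t\le T\}$. The fields $X_a$ are divergence free, and $X_3$ is tangent to $\{t=T\}$.
\end{proof}

\section{Nearby towers and the choice of the phase.}

In this section we find the tower that belongs over each point of $\Gamma$, and we assemble these towers into a first approximate solution.

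When $\ve=0$, the variable $y$ is only a parameter, and
\begin{equation}\label{H0}
\frac{\cH_0}{\sqrt{\det\gamma}}=X_1\frac{X_1U}{W}+X_2\frac{X_2U}{W}+s\,X_3\frac{X_3U}{W},
\end{equation}
where $s=|k|_\gamma^2$ and $W^2=(X_1U)^2+(X_2U)^2+s(X_3U)^2$. This is the mean curvature of a surface for the flat metric $d\xi^2+s^{-1}dz^2$. Its linearization in $u$ at $u=0$, $s=1$ is $-J$, where
\[
Jv=(\Delta_\Sigma+|A_\Sigma|^2)(v\,N\cdot\nu).
\]
On the ends, $J-\partial_t^2-\partial_z^2$ has coefficients $O(e^{-t})$ and no term of order zero.

Let $C^l_\beta$ be the space of functions on $\Sigma$ whose $C^{l,1/2}$ norm on unit balls is $O(e^{-\beta t})$. Let $\nu_z$ be the vertical component of $\nu$, and fix $\psi\in C_c^\infty(\Sigma)$ with $\int\psi\,\nu_z\,dA=1$. Fix also a plane $\cB\subset\R^{2m}$ on which the map $d\Theta(0)\colon b\mapsto\sum b_ie_i^\perp$ is an isomorphism onto $\R^2$.

\begin{lemma}\label{lin}
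For $\frac14\le\beta\le\frac34$, the operator
\[
(v,a,b,\lambda)\longmapsto J\Big(v+\sum_i\chi_i(a_i+b_it)\Big)+\lambda\psi
\]
from $C^4_\beta\times\R^{2m}\times\cB\times\R$ to $C^2_\beta$ has a right inverse, bounded independently of $\beta$.
\end{lemma}

\begin{proof}
We use the Fredholm theory on manifolds with cylindrical ends \cite{lm,mp}. The indicial roots of $J$ are the integers. So $J\colon C^4_\beta\to C^2_\beta$ is Fredholm, and its range is the annihilator of the Jacobi fields $\zeta$ which have the form $\alpha_i+\alpha_i't+O(e^{-t/2})$ on the ends. By Green's formula,
\[
\int_\Sigma\zeta\,J\big(\chi_i(a_i+b_it)\big)\,dA=2\pi(\alpha_ib_i-\alpha_i'a_i).
\]
Suppose that $\zeta$ annihilates the range of the operator in the statement. Varying $a$ gives $\alpha_i'=0$. Then $\zeta=\nu\cdot E$ by Proposition~\ref{tower}, and $\alpha_i=e_i^\perp\cdot E$. Varying $b\in\cB$ shows that $E$ is vertical, and varying $\lambda$ shows that $E=0$. Thus the operator is Fredholm and onto. After conjugation by $e^{\beta t}$ it depends continuously on $\beta$, which gives the uniform bound.
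\end{proof}

\begin{proposition}\label{family}
There are $v_*(b,s)\in C^4_{3/4}$ and $a(b,s)\in\R^{2m}$, analytic near $(b,s)=(0,1)$ and zero at that point, such that
\[
u_*(b,s)=v_*+\sum_i\chi_i(a_i+b_it)
\]
makes (\ref{H0}) vanish whenever $\Theta(b)=0$.
\end{proposition}

\begin{proof}
Insert $u=v+\sum\chi_i(a_i+(b_i+b_i')t)$, with $b'\in\cB$, into (\ref{H0}). Vertical planes are minimal, so the result is an analytic map into $C^2_{3/4}$. By Lemma~\ref{lin} and the implicit function theorem, there are $v,a,b',\lambda$, analytic in $(b,s)$ and zero at $(0,1)$, for which (\ref{H0}) equals $\lambda\psi$.

Lemma~\ref{cons}, with $\ve=0$ and $T\to\infty$, gives $\lambda\int\psi\,X_3U\,d\mu=0$. At $u=0$ we have $X_3U\,d\mu=\nu_z\,dA$. So the integral is near $1$, and $\lambda=0$. The surface is therefore minimal, and the horizontal fluxes of its ends add up to zero, that is, $\Theta(b+b')=0$. The map $b'\mapsto\Theta(b+b')$ is injective near $0\in\cB$. Hence $b'=0$ when $\Theta(b)=0$.
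\end{proof}

By (\ref{bal}), we may take $b=b(y)$. For $\ve=0$, $T=\infty$ and $u=u_*(b(y),|k|^2_\gamma)$, the quantity $\Phi^j_\ve$ becomes
\[
\Phi_*^j(y,k)=\sqrt{\det\gamma}\;c\big(b(y),|k|^2_\gamma\big)\,\gamma^{jl}k_l,
\qquad c(b,s)=\int_\Sigma\frac{(X_3U)^2}{W}\,d\mu .
\]
The function $c$ is analytic, and $c_0=c(0,1)=\int_\Sigma\nu_z^2\,dA$ is positive. We define the leading phase $\varphi_0$ by the Cauchy problem
\begin{equation}\label{phase}
\sum_j\partial_{y_j}\big(\Phi^j_*(y,d\varphi_0)\big)=0,\qquad
\varphi_0=y_1,\quad\partial_{y_2}\varphi_0=0\quad\text{on }\{y_2=0\}.
\end{equation}
The coordinate $y_2$ exists because $n\ge3$. At the origin the coefficient of $\partial_{y_2}^2\varphi_0$ is $c_0$, so the Cauchy--Kovalevskaya theorem gives an analytic solution near $0$. We write $k^0=d\varphi_0$ and $\Phi_*=\Phi_*(y,k^0)$.

Although we do not use it, scaling shows that $c(b,s)=s^{-3/2}c(b,1)$. The equation in (\ref{phase}) thus reads ${\rm div}_\Gamma\big(c(b,1)\,|\nabla\varphi_0|^{-3}\nabla\varphi_0\big)=0$, and it is hyperbolic.

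We will also need a function whose gradient points along the handles. Let $\eta(y)$ be the analytic solution of
\begin{equation}\label{eta}
\langle d\eta,d\varphi_0\rangle_\gamma=0,\qquad \eta=y_2\quad\text{on }\{y_1=0\}.
\end{equation}

We now magnify everything by a factor $1/\rho$, where $\rho>0$ is small and independent of $\ve$. That is, we replace the coefficients $g(x,y)$ by $g(\rho x,\rho y)$, and each of the functions $f_i,\varphi_0,\eta$ by $\rho^{-1}$ times its value at $\rho$ times the argument. All the equations above are preserved. On any fixed complex polydisc, the functions $g-I$, $f_i$, $\varphi_0-y_1$ and $\eta-y_2$ are then holomorphic and $O(\rho)$.

Our first approximation is
\begin{equation}\label{u0}
u^0=u_*\big(b(y),|k^0|_\gamma^2\big)+\sum_i\chi_i\big(\ve^{-1}f_i(\ve t,y)-b_i(y)\,t\big).
\end{equation}

\begin{lemma}\label{first}
Let $T\le1/\ve$, and let $y\in\C^{n-1}$ with $\max|y_j|\le2$. On $\Sigma_T$, in $C^{2,1/2}$ on unit balls, $\cH_\ve(u^0,k^0)$ is the sum of a term $O(\ve e^{-t/2})$ and a term $O(\ve^2)$ which is independent of $z$ on the ends. Moreover,
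\[
\Phi_\ve(u^0,k^0)=\Phi_*+O(\ve+e^{-T/2}).
\]
\end{lemma}

\begin{proof}
On a fixed compact part of $\Sigma$, everything is smooth in $\ve$ and $\cH_0=0$. On the $i$-th end the total height is $w_\ve+\hat w$, where
\[
w_\ve=\ve^{-1}f_i(\ve t,y)+a_i^0+a_i ,
\]
and $\hat w=O(e^{-3t/4})$ does not depend on $\ve$. In the variables $(\tau,y)$, the function $\ve w_\ve$ differs from the minimal graph $f_i$ by $O(\ve)$, with all derivatives. So the value of $\cH_\ve$ at the height $w_\ve$ is $O(\ve^2)$, and it is independent of $z$.

The change in $\cH_\ve$ caused by adding $\hat w$ is an averaged linearization applied to $\hat w$. This change is zero when $\ve=0$. The coefficients of the linearization differ from their values at $\ve=0$ by $O(\ve(1+t))$. Hence the change is $O(\ve(1+t)e^{-3t/4})$. The same bound holds for the difference of the integrands of $\Phi_\ve$ and $\Phi_*$, because $X_3U=-\partial_z\hat w$.
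\end{proof}

\section{Approximation to exponential order.}

We now correct $u^0$ and $\varphi_0$ by polynomials in $y$. Let $K$ be a large constant, to be chosen, and put
\[
\sigma=K^2\ve,\qquad T=1/\sigma,\qquad L=\lfloor T/4\rfloor .
\]
We always take $\ve$ small in terms of $K$. Until $K$ is fixed, $C$ denotes constants that do not depend on $K$, $\rho$ or $\ve$. We write $\Pi$ for the operation of taking the Taylor polynomial of degree $L$ at $y=0$.

Let $D\subset\C^{n-1}$ be the unit ball of the norm $\|y\|=\max_{l\ne2}|y_l|+K|y_2|$. For $l\ne2$, let $I_lw=\int_0^{y_2}\partial_{y_l}w\,dy_2$. This operator preserves degree. If $w$ is a homogeneous polynomial of degree $j$ with values in a Banach space, and $|w|$ denotes its supremum on $D$, then
\begin{equation}\label{poly}
|\partial_{y_l}w|\le eKj\,|w|\quad\text{for all }l,\qquad |I_lw|\le\frac eK\,|w|\quad\text{for }l\ne2 .
\end{equation}
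Indeed, Cauchy's estimate on a disc of radius $1/j$ for the norm $\|\cdot\|$ gives the first bound. For $l\ne2$ it gives $|\partial_{y_l}w(y)|\le ej\,|w|\,\|y\|^{j-1}$, and integration in $y_2$ gives the second.

For a function $a$ on $\Sigma_T$, let $|a|_p$ be its $C^{2,1/2}$ norm on the unit ball about $p$. On the ends, let $\bar a$ be its average in $z$, and let $a^\circ=a-\bar a$. Given positive weights $\omega_j$, set
\[
|a|_{(j)}=\sup_{p\in\Sigma_T}e^{-\sigma jt}\Big(\omega_j^{-1}|a|_p+e^{t/2}|a^\circ|_p\Big),
\]
where the last term is present only on the ends. For a polynomial $a=\sum_{j\le L}a_j(p,y)$, with $a_j$ homogeneous of degree $j$ in $y$, set
\[
\|a\|=\sum_{j=0}^L\ \sup_{y\in D}|a_j(\cdot,y)|_{(j)} .
\]
We use four spaces of polynomials with real coefficients, given by the weights
\[
\begin{array}{ll}
\cA:\ \omega_j=1, & \cY:\ \omega_j=e^{-t/2}+\sigma(j+1),\\[3pt]
\cD:\ \omega_j=e^{-t/2},\qquad & \cX_0:\ \omega_j=\min\big\{1+t,\ \frac1{\sigma(j+1)}\big\}.
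\end{array}
\]
Let $\cS\subset\cA$ consist of the polynomials independent of $p$, and define $\cX$ by
\[
\|v\|_\cX=\|v\|_{\cX_0}+\|\nabla v\|_\cA+\|\nabla^2v\|_\cY .
\]
The factor $e^{\sigma jt}$ allows the radius of convergence in $y$ to shrink along the ends, as it does in a Cauchy problem.

Since $\sigma j\le\frac14$ and $\sigma t\le1$, the following properties hold with uniform constants.
\begin{enumerate}
\item[(a)] The inclusions $\cD\subset\cY\subset\cA$ are bounded, and so is integration over $\Sigma_T$ as a map $\cD\to\cS$.
\item[(b)] The truncated product $\Pi(ab)$ is bounded on $\cA\times\cA\to\cA$, on $\cA\times\cY\to\cY$ and on $\cA\times\cD\to\cD$. Here one uses $(ab)^\circ=a^\circ\bar b+\bar ab^\circ+(a^\circ b^\circ)^\circ$ and the fact that these three weights do not decrease with $j$.
\item[(c)] If $a$ is holomorphic for $\max|y_l|\le2$, then $\|\Pi a\|\le2\sup_y|a(\cdot,y)|_{(0)}$ in each of $\cA,\cY,\cD$. This is Cauchy's estimate.
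\item[(d)] If $y\in\frac13D$, then $|a(\cdot,y)|_{(0)}\le C\|a\|$ in all four spaces, because the sequence $(j+1)(e/3)^j$ is bounded.
\end{enumerate}

The next lemma says that derivatives along $\Gamma$ are small perturbations.

\begin{lemma}\label{slow}
For $v\in\cX$ and $\kappa\in\cS$, we have $\|\ve\partial_y\kappa\|_\cS\le\frac CK\|\kappa\|_\cS$ and
\[
\|\ve v\|_\cA+\|\ve\partial_yv\|_\cA+\|\ve\partial_y\nabla v\|_\cY+\|\ve^2\partial_y^2v\|_\cY\le\frac CK\|v\|_\cX .
\]
\end{lemma}

\begin{proof}
By (\ref{poly}), applying $\ve\partial_y$ in degree $j$ costs a factor $e\sigma j/K\le C/K$. Lowering the degree in the weight costs $e^{\sigma t}\le e$. This proves the claim for $\kappa$ and for the oscillating parts $(\cdot)^\circ$.

For the other part of the norm, omit the common factor $e^{\sigma jt}$. Then $v_j$ has size $1/(\sigma(j+1))$ and $\nabla v_j$ has size $1$. So the four terms have sizes $K^{-2}$, $C/K$, $C\sigma j/K$ and $C\sigma j/K^2$. The last two have degrees $j-1$ and $j-2$, in which the weight of $\cY$ is at least $\sigma j/2$.
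\end{proof}

\begin{lemma}\label{inv}
There are linear maps $R\colon\cY\to\cX$ and $\lambda\colon\cY\to\cS$, of norm at most $C$, such that $JRF=F-\lambda(F)\psi$ on $\Sigma_T$.
\end{lemma}

\begin{proof}
We work in one degree $j$ at a time, with $y$ as a parameter. Let $|F|_{(j)}\le1$. Extend $F$ to $\Sigma$, with support in $\Sigma_{T+1}$, by a fixed extension operator in the variable $t$. Define
\[
v_1=\sum_i\chi_i\int_{t_0}^t\!\int_{t_0}^{t'}\bar F\,dt''\,dt' .
\]
For $t\le T+1$ we have $|\bar F|\le Ce^{-t/4}+C\sigma(j+1)e^{\sigma jt}$. Integrating, and using $\sigma t\le2$ when $j=0$, we get
\[
|\nabla v_1|\le Ce^{\sigma jt},\qquad |v_1|\le C\min\Big\{1+t,\frac1{\sigma(j+1)}\Big\}\,e^{\sigma jt}
\]
on $\Sigma_{T+1}$. The first bound persists on all of $\Sigma$. Also $\partial_t^2v_1=\bar F$ for $t\ge t_0+1$. Thus $v_1$ satisfies the bounds that define $\cX$ in degree $j$.

For $t\ge t_0+1$, the function $F-Jv_1$ equals $F^\circ$ plus derivatives of $v_1$ with coefficients $O(e^{-t})$. So it is bounded in $C^2_\beta$ for $\beta=\frac12-\sigma j\in[\frac14,\frac12]$. Lemma~\ref{lin} gives $\lambda$ and $v_2=v+\sum\chi_i(a_i+b_it)$ with $Jv_2+\lambda\psi=F-Jv_1$. Since $\sigma(j+1)(1+t)\le Ce^{\sigma jt}$ on $\Sigma_T$, the function $v_2$ also satisfies the required bounds. Put $RF=v_1+v_2$.
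\end{proof}

For $v\in\cX$ and $\kappa\in\cS$, set
\[
u=u^0+v,\qquad \varphi=\varphi_0+\int_0^{y_2}\kappa\,dy_2 .
\]
Then $k_2=k_2^0+\kappa$, and $k_l=k_l^0+I_l\kappa$ for $l\ne2$. The purpose of $\kappa$ is to remove the multiplier $\lambda$ by means of Lemma~\ref{cons}. To this end, define
\[
\cE=(\Phi_\ve^2-\Phi_*^2)+\sum_{l\ne2}I_l(\Phi_\ve^l-\Phi_*^l).
\]
By (\ref{phase}), we have $\partial_{y_2}\cE=\sum_j\partial_{y_j}\Phi^j_\ve$.

\begin{proposition}\label{trunc}
If $K$ is large and $\rho$ is small, then for all small $\ve$ there are $v\in\cX$ and $\kappa,\lambda\in\cS$, of norm $O(\ve)$, such that
\[
\Pi\,\cH_\ve(u,k)=\lambda\psi,\qquad \Pi\,\cE=0 .
\]
\end{proposition}

\begin{proof}
Let $\chi\in C_c^\infty(\Sigma)$ equal $1$ on a neighborhood of the complement of the ends, and write $u_z=\sum\chi_i\,\partial_zu$. We sort the quantities that enter $\cH_\ve$ into two groups:
\begin{align*}
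\zeta&=\big(\chi u,\ \nabla u,\ \ve\partial_yu,\ k-dy_1,\ \ve\partial_yk,\ G-I\big),\\
\zeta'&=\big(\nabla^2u,\ u_z,\ \ve\partial_y\nabla u,\ \ve^2\partial_y^2u,\ \ve(\partial g)(\ve\xi,y)\big).
\end{align*}
Expanding the definitions gives
\begin{equation}\label{struct}
\cH_\ve=B_0(p,\zeta)+B_1(p,\zeta)\,\zeta',\qquad
\Phi_\ve=\int_{\Sigma_T}\big(B_2(p,\zeta)+B_3(p,\zeta)\,u_z\big)\,dp .
\end{equation}
Here the $B_i$ depend only on $\Sigma$, $n$ and our fixed choices on $\Sigma$. They are smooth in $p$ and holomorphic for $\zeta$ in a fixed neighborhood of $0$. Far out on an end they depend on $p$ only through the derivatives of $h_i$. Consequently $B_0$ and $B_2$ are $O(e^{-t})$, while $B_1$ and $B_3$ are independent of $p$ up to $O(e^{-t})$.

Expand the $B_i$ in power series in $\zeta$. By (a) and (b), the formulas (\ref{struct}) express $\Pi\cH_\ve\in\cY$ and $\Pi\Phi_\ve^j\in\cS$ as analytic functions of $\Pi\zeta\in\cA$ and $\Pi\zeta'\in\cY$, where we measure the entry $u_z$ in $\cD$. These functions are defined on a fixed ball about $0$, and their first two derivatives are bounded there by $C$.

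When $(v,\kappa)=0$, all entries of $\Pi\zeta$ and $\Pi\zeta'$ have norm $O(\rho)$. This follows from (c), from $\ve\le\sigma$ and $\ve t\le1$, and from the bounds
\[
u^0=O(\rho(1+t)),\qquad \nabla u^0=O(\rho),\qquad \nabla^2u^0=O\big(\rho(e^{-3t/4}+\ve)\big)
\]
and $(u^0)^\circ=O(\rho e^{-3t/4})$. These bounds are read off from (\ref{u0}) and also hold for the derivatives in $y$.

The entries depend on $(v,\kappa)$ as follows. The entries $\chi u$, $\nabla u$, $\nabla^2u$, $u_z$ and $k_2$ are affine, with linear parts bounded by $C$; for $u_z$, note that $\partial_zv=(\partial_zv)^\circ$. The two entries containing $g$ depend on $v$ only through $\ve v$, and by (b) their derivatives are $O(\rho)$. All other entries are affine, with linear parts bounded by $C/K$, by (\ref{poly}) and Lemma~\ref{slow}.

At $\zeta=\zeta'=0$, the five entries listed first contribute $-Jv$ to the linearization of $\cH_\ve$, since (\ref{H0}) depends on $k$ only through $|k|^2$. They contribute $\kappa\int_{\Sigma_T}\nu_z^2\,dA$ to that of $\Phi^2_\ve$, since $q_4=k_2X_3U-\ve\partial_{y_2}u$ vanishes there. The other $\Phi_\ve^l$ enter $\cE$ through the operators $I_l$, which have norm at most $e/K$. Therefore, on the ball $\|v\|_\cX+\|\kappa\|_\cS\le\delta_0$, the derivative of $(v,\kappa)\mapsto(\Pi\cH_\ve,\Pi\cE)$ differs from $(v,\kappa)\mapsto(-Jv,c_0\kappa)$ by at most
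\[
C(\delta_0+\rho+K^{-1}+e^{-T}).
\]

Now put $v=RF$ and consider the map
\[
(F,\kappa)\longmapsto\big(F-\lambda(F)\psi+\Pi\cH_\ve,\ \ \kappa-c_0^{-1}\Pi\cE\big)
\]
on $\cY\times\cS$. By Lemma~\ref{inv} and the last estimate, it has Lipschitz constant at most $\frac12$ on a small fixed ball, provided $K$ is large and $\rho,\ve$ are small. By Lemma~\ref{first} and (c), its value at $0$ is $O(\ve)$. So it has a fixed point of norm $O(\ve)$, and this is the desired solution.
\end{proof}

From now on $K$ is fixed, and constants may depend on it. By (d), for $y\in\frac13D$ we have $k=k^0+O(\ve)$ and, in $C^{2,1/2}$ on unit balls,
\begin{equation}\label{point}
\begin{gathered}
v=O(\ve(1+t)),\qquad \nabla v=O(\ve),\\
\nabla^2v=O\big(\ve(e^{-t/2}+\ve)\big),\qquad X_3U=O(e^{-t/2}).
\end{gathered}
\end{equation}

\begin{proposition}\label{expo}
There is a constant $c_1>0$ such that $\cH_\ve(u,k)=O(e^{-c_1/\ve})$ in $C^{2,1/2}(\Sigma_T)$, uniformly for $y\in\frac18D$.
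\end{proposition}

\begin{proof}
By (d), the entries of $\zeta$ and $\zeta'$ are small for $y\in\frac13D$. So $\cH_\ve-\lambda\psi$ and $\Phi_\ve$ are bounded holomorphic functions of $y$ in the interior of $\frac13D$, and ${\rm div}\,\Phi_\ve=\partial_{y_2}\cE$ is bounded on $\frac14D$. By Proposition~\ref{trunc}, both $\cH_\ve-\lambda\psi$ and ${\rm div}\,\Phi_\ve$ vanish to order at least $L$ at $y=0$. The Schwarz lemma on complex lines shows that both are $O(2^{-L})$ on $\frac18D$.

Lemma~\ref{cons} extends to complex $y$ by analytic continuation. Together with (\ref{point}), it gives
\[
\lambda\int\psi\,X_3U\,d\mu=O(2^{-L}+e^{-T/2}).
\]
The integral is $1+O(\rho+\ve)$, so $\lambda$ obeys the same bound. Both $L$ and $T$ are comparable to $1/\ve$.
\end{proof}

\section{The geometry and embeddedness of the bent towers.}

Let $B_\delta$ be the coordinate ball of radius $\delta$ about $o$. Choose $\delta_1<K^{-2}/2$ so small that all real $y$ with $|y|\le2\delta_1$ lie in $\frac1{16}D$. Let $M_\ve$ be the part in $B_{\delta_1}$ of the bent tower (\ref{bent}) defined by the functions $u$ and $\varphi$ just constructed. On the ends $\ve t\le|x|$, so only points $p$ with $t<\delta_1/\ve<T/2$ occur.

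\begin{proposition}\label{geom}
If $\rho$ and then $\delta_1$ are chosen small, the following hold for all small $\ve$.
\begin{enumerate}
\item $M_\ve$ is a two-sided hypersurface, properly embedded in $B_{\delta_1}$. In the metric $\ve^{-2}g$, it has uniformly bounded local $C^{4,1/2}$ geometry and a tubular neighborhood of uniform width, and its mean curvature is $O(e^{-c_1/\ve})$ in $C^{0,1/2}$.
\item As $\ve\to0$, $M_\ve$ converges to $V$ as a varifold. Away from $\Gamma$ it consists of $2m$ graphs which converge in $C^1$ to $M_1,\dots,M_{2m}$.
\item Let $\cP=|A|^2+{\rm Ric}(\nu,\nu)$ be the potential of the Jacobi operator of $M_\ve$. With derivatives taken on $M_\ve$ in the metric $g$, there is a constant $B$ independent of $\ve$ such that
\begin{equation}\label{hyp}
|\nabla^2\eta|\le B,\qquad |\cP|+|\langle\nabla\eta,\nabla\cP\rangle|\le B\ve^{-2}.
\end{equation}
Moreover, $\eta=O(\delta)$ and $|\nabla\eta|^2=1+O(\delta+\ve)$ on $M_\ve\cap B_\delta$.
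\end{enumerate}
\end{proposition}

\begin{proof}
Consider the surface $\Sigma^y=\{\Psi(p,u(p,y)):t\le2\delta_1/\ve\}$. On a fixed compact set it is an $O(\rho+\ve)$ perturbation of $\Sigma$ in $C^1$. By (\ref{u0}) and (\ref{point}), its $i$-th end has height
\[
w=\ve^{-1}f_i(\ve t,y)+a_i^0+O(\rho+e^{-3t/4})+O(\ve(1+t)).
\]
For large $t$, ends with different directions $e_i$ lie in disjoint thin sectors. For two ends with the same direction, the first terms are weakly ordered in the same way as the ends of $\Sigma$, by our numbering. The second terms are a positive distance apart by Proposition~\ref{tower}. The errors are much smaller than this distance when $t$ is large and $\rho,\delta_1$ are small. So $\Sigma^y$ is embedded, with a tubular neighborhood of uniform width.

The local defining function of $M_\ve$ has differential
\begin{equation}\label{q}
q=(X_1U)\,dx_1+(X_2U)\,dx_2+(X_3U)\,d\varphi-\ve\,d_yu ,
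\end{equation}
which is bounded away from zero. Thus the map $(x,y)\mapsto(x/\ve,\varphi/\ve,y)$ is transverse to the embedded hypersurface $\bigcup_y\Sigma^y\times\{y\}$, and $M_\ve$ is the preimage of that hypersurface. Item 1 now follows from (\ref{point}) and Proposition~\ref{expo}, with Cauchy's estimate for the derivatives in $y$.

The $i$-th end gives the graph of $\ve\,w(\tau/\ve,\varphi/\ve,y)$. This function is $f_i+O(\ve)$, and its gradient is that of $f_i$ up to $O(e^{-\tau/2\ve}+\ve)$. The rest of $M_\ve$ lies within $O(\ve)$ of $\Gamma$, so it has area $O(\ve)$ by item 1. This proves item 2.

For item 3, write $\ve'=\ve(1+t)$. On $M_\ve$ we have $g=dx^2+\gamma+O(\ve')$, $d\varphi=d\varphi_0+O(\ve)$ and $\ve\,d_yu=O(\ve')$. By (\ref{eta}), the forms $dx_1$, $dx_2$ and $d\varphi$ take values $O(\ve')$ on the ambient gradient of $\eta$. By (\ref{q}), the normal component of that gradient is $O(\ve')$ too. Since $\ve'\le|x|+C\ve$ and $d\eta(0)=dy_2$, the last statement of item 3 follows.

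By (\ref{u0}) and (\ref{point}), the quantities $Z_aZ_bU$ and their first derivatives in $p$ are $O(e^{-t/2}+\ve)$. The same is then true of $\ve A$. The Hessian of $\eta$ on $M_\ve$ is the ambient Hessian plus the normal derivative of $\eta$ times $A$. The second term is $O\big((1+t)(e^{-t/2}+\ve)\big)$, which is bounded.

Finally, $\ve^2\cP$ is the restriction to $M_\ve$ of a bounded function of $(p,y)$. Its derivative in $y$ is bounded, and its derivative in $p$ is $O(e^{-t/2}+\ve)$. Along the tangential gradient of $\eta$, the point $y$ moves with bounded speed. The variables $\xi=x/\ve$ and $z=\varphi/\ve$, and hence $p$, move with speed $O(1+t)$. So the derivative of $\ve^2\cP$ in this direction is bounded.
\end{proof}

\section{The proof of Theorem~\ref{main} in the even case.}

The full gradient of $\cP$ has size $\ve^{-3}$. The point of (\ref{hyp}) is that its derivative along the handles has size only $\ve^{-2}$. This lets us use a Carleman parameter of order $1/\ve$.

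\begin{lemma}\label{carl}
Given $n$ and $B$, there are $\delta_2>0$ and $C_1$ with the following property. Let $\eta$ and $\cP$ be functions on a Riemannian $n$-manifold $\Omega$ which satisfy (\ref{hyp}) for some $\ve\le1$. Suppose that $|\eta|\le\delta\le\delta_2$ and $\big||\nabla\eta|^2-1\big|\le\delta_2$. Then
\[
\|w\|_{L^2}\le e^{C_1\delta/\ve}\,\|(\Delta+\cP)w\|_{L^2}\qquad\text{for all } w\in C_c^2(\Omega).
\]
\end{lemma}

\begin{proof}
Put $B'=(2n+4)B+1$, $a=6B+3B'+2$ and $a'=a+B'$. Let $h=\eta+\frac a2\eta^2$, so that
\[
\nabla h=(1+a\eta)\nabla\eta,\qquad \nabla^2h=a\,d\eta\otimes d\eta+(1+a\eta)\nabla^2\eta .
\]
If $\delta_2$ is small, then $\nabla^2h\ge-2B$, $|\nabla h|^2\le\frac32$, and
\[
4B\le a'-\Delta h\le2B',\qquad 2\,\nabla^2h(\nabla h,\nabla h)\ge a-6B .
\]
For $\Lambda>0$, set $v=e^{\Lambda h}w$, $Q=\Lambda^2|\nabla h|^2+\cP$ and
\[
Sv=\Delta v+Qv,\qquad Yv=2\langle\nabla h,\nabla v\rangle+a'v .
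\]
Then $e^{\Lambda h}(\Delta+\cP)w=Sv-\Lambda Yv+\Lambda(a'-\Delta h)v$. Integration by parts gives
\begin{align*}
-\int Sv\;Yv&=\int\Big(2\nabla^2h(\nabla v,\nabla v)+(a'-\Delta h)|\nabla v|^2\Big)\\
&\qquad+\int\Big(\langle\nabla h,\nabla Q\rangle-(a'-\Delta h)Q\Big)v^2 .
\end{align*}
The first integrand is nonnegative. By (\ref{hyp}), the coefficient of $v^2$ is at least
\[
(a-6B-3B')\Lambda^2-2B(1+B')\ve^{-2}.
\]
This is at least $\Lambda^2$ if $\Lambda=C/\ve$ with $C=C(n,B)$ large. Hence $\|Sv-\Lambda Yv\|^2\ge-2\Lambda\int Sv\,Yv\ge\Lambda^3\|v\|^2$. Increasing $C$ if necessary, we get
\[
\|e^{\Lambda h}(\Delta+\cP)w\|\ge(\Lambda^{3/2}-2B'\Lambda)\|v\|\ge\|v\| .
\]
Since $|h|\le2\delta$, the lemma follows.
\end{proof}

We can now prove that item 1 of Theorem~\ref{main} implies item 2. Fix a small $\delta>0$ and let $\Omega=M_\ve\cap B_{3\delta}$. By Proposition~\ref{geom}, Lemma~\ref{carl} applies on $\Omega$ for all small $\ve$, with $C\delta$ in place of $\delta$. The operator $\Delta+\cP$ is formally self-adjoint. So for $F\in L^2(\Omega)$, the functional $(\Delta+\cP)w\mapsto\int Fw$, $w\in C_c^2(\Omega)$, is well defined and bounded. Its Riesz representative, in the closure of its domain, is a distributional solution of $(\Delta+\cP)w=F$. This solution depends linearly on $F$ and has norm at most $e^{C\delta/\ve}\|F\|_{L^2}$.

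Pass to the metric $\ve^{-2}g$, and let $\mathcal J$ be the Jacobi operator of $M_\ve$ in this metric. Now $M_\ve$ has bounded local geometry and area $O(\ve^{-n})$. By the interior Schauder estimates, the right inverse of $\mathcal J$ just constructed is an operator
\[
\mathcal R\colon\ C^{0,1/2}_c(M_\ve\cap B_{2\delta})\to C^{2,1/2}(M_\ve\cap B_{2\delta}),\qquad \|\mathcal R\|\le e^{C_2\delta/\ve}.
\]
Here $C_2$ does not depend on $\delta$, and we have absorbed powers of $\ve$ by taking $\ve$ small in terms of $\delta$. The constant $c_1$ does not depend on $\delta$ either. We choose $\delta$ so that $C_2\delta\le c_1/4$.

With the appropriate sign convention, the normal graph of a small function $w$ over $M_\ve$ has mean curvature $H+\mathcal Jw+\mathcal Q(w)$. Here $H=O(e^{-c_1/\ve})$ is the mean curvature of $M_\ve$, $\mathcal Q(0)=0$, and
\[
\|\mathcal Q(w)-\mathcal Q(w')\|_{C^{0,1/2}}\le C\big(\|w\|_{C^{2,1/2}}+\|w'\|_{C^{2,1/2}}\big)\|w-w'\|_{C^{2,1/2}} .
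\]
Let $\vartheta$ be a fixed cutoff function, supported in $B_{2\delta}$ and equal to $1$ on $B_{3\delta/2}$. For small $\ve$, the map
\[
w\longmapsto-\mathcal R\big(\vartheta\,(H+\mathcal Q(w))\big)
\]
sends the ball of radius $e^{-c_1/2\ve}$ into itself, with Lipschitz constant $O(e^{-c_1/4\ve})$. The graph of its fixed point is minimal over $M_\ve\cap B_{3\delta/2}$, and it is smooth there by elliptic regularity.

By item 1 of Proposition~\ref{geom}, the intersection of this graph with $O=B_\delta$ is properly embedded in $O$. By item 2, it converges to $V$ in $O$ as $\ve\to0$. Away from $\Gamma$ it consists of $2m$ minimal graphs that converge in $C^1$, and hence smoothly. This completes the proof in the even case.

\section{The odd case and the proofs of the corollaries.}

Suppose that item 2 of Theorem~\ref{main} holds. White's theorem \cite[Theorem 1.1]{wh} states that if integral varifolds in an open subset of Euclidean space converge with locally bounded first variation, and the boundaries of their mod $2$ chains converge, then these chains converge to the mod $2$ chain of the limit varifold. We apply it after embedding a neighborhood of $o$ isometrically in a Euclidean space. Our hypersurfaces have no boundary, so the chain of $V$ has none. But its boundary is $\Gamma$ with multiplicity $\sum\theta_i$ mod $2$. Thus $\sum\theta_i$ cannot be odd, and Theorem~\ref{main} is proved.

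Corollary~\ref{cross} is the case of four sheets of multiplicity one.

For Corollary~\ref{blow}, take analytic Fermi coordinates along the given submanifold $\Gamma$. The Cauchy--Kovalevskaya theorem gives two minimal hypersurfaces which contain $\Gamma$ and are tangent along it to $\{x_1=0\}$ and $\{x_2=0\}$, respectively. Apply Theorem~\ref{main} to their union. After shrinking $O$, the resulting sequence has bounded area, and it has locally bounded curvature off $\Gamma$. If a subsequence had bounded curvature near a point of $\Gamma$, then it would contain graphs converging in $C^1$ to both hypersurfaces near that point. These graphs would cross, contrary to embeddedness. Hence the curvature blow-up set is exactly $\Gamma\cap O$.

\begin{thebibliography}{99}

\bibitem{csw}
A.~Carlotto, M.~B. Schulz, and D.~Wiygul.
\newblock Infinitely many pairs of free boundary minimal surfaces with the same topology and symmetry group.
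\newblock arXiv:2205.04861.

\bibitem{cr}
C.~Cos\'in and A.~Ros.
\newblock A Plateau problem at infinity for properly immersed minimal surfaces with finite total curvature.
\newblock {\em Indiana Univ. Math. J.}, 50:847--879, 2001.

\bibitem{ho}
L.~H\"ormander.
\newblock {\em Linear Partial Differential Operators}.
\newblock Springer-Verlag, 1963.

\bibitem{kap1}
N.~Kapouleas.
\newblock Complete embedded minimal surfaces of finite total curvature.
\newblock {\em J. Differential Geom.}, 47:95--169, 1997.

\bibitem{kap2}
N.~Kapouleas.
\newblock Doubling and desingularization constructions for minimal surfaces.
\newblock In {\em Surveys in Geometric Analysis and Relativity}, International Press, 2011. arXiv:1012.5788.

\bibitem{kar}
H.~Karcher.
\newblock Embedded minimal surfaces derived from Scherk's examples.
\newblock {\em Manuscripta Math.}, 62:83--114, 1988.

\bibitem{kr}
B.~Krummel.
\newblock Regularity of minimal hypersurfaces with a common free boundary.
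\newblock {\em Calc. Var. Partial Differential Equations}, 51:525--537, 2014. arXiv:1309.6245.

\bibitem{lm}
R.~B. Lockhart and R.~C. McOwen.
\newblock Elliptic differential operators on noncompact manifolds.
\newblock {\em Ann. Scuola Norm. Sup. Pisa}, 12:409--447, 1985.

\bibitem{mrt}
L.~Mazet, M.~M. Rodr\'iguez, and M.~Traizet.
\newblock Saddle towers with infinitely many ends.
\newblock {\em Indiana Univ. Math. J.}, 56:2821--2838, 2007.

\bibitem{mp}
V.~G. Maz'ya and B.~A. Plamenevskii.
\newblock Estimates in $L_p$ and in H\"older classes and the Miranda--Agmon maximum principle for solutions of elliptic boundary value problems in domains with singular points on the boundary.
\newblock {\em Math. Nachr.}, 81:25--82, 1978.

\bibitem{mr}
W.~H. Meeks~III and H.~Rosenberg.
\newblock The maximum principle at infinity for minimal surfaces in flat three manifolds.
\newblock {\em Comment. Math. Helv.}, 65:255--270, 1990.

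\bibitem{mw}
W.~H. Meeks~III and M.~Weber.
\newblock Bending the helicoid.
\newblock {\em Math. Ann.}, 339:783--798, 2007.

\bibitem{ne}
A.~I. Neishtadt.
\newblock The separation of motions in systems with rapidly rotating phase.
\newblock {\em J. Appl. Math. Mech.}, 48:133--139, 1984.

\bibitem{pa}
F.~Pacard.
\newblock Higher-dimensional Scherk's hypersurfaces.
\newblock {\em J. Math. Pures Appl.}, 81:241--258, 2002.

\bibitem{pt}
J.~P\'erez and M.~Traizet.
\newblock The classification of singly periodic minimal surfaces with genus zero and Scherk-type ends.
\newblock {\em Trans. Amer. Math. Soc.}, 359:965--990, 2007.

\bibitem{tr}
M.~Traizet.
\newblock Construction de surfaces minimales en recollant des surfaces de Scherk.
\newblock {\em Ann. Inst. Fourier}, 46:1385--1442, 1996.

\bibitem{wh}
B.~White.
\newblock Currents and flat chains associated to varifolds, with an application to mean curvature flow.
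\newblock {\em Duke Math. J.}, 148:41--62, 2009. arXiv:0805.2003.

\bibitem{whi}
G.~B. Whitham.
\newblock {\em Linear and Nonlinear Waves}.
\newblock Wiley, 1974.

\bibitem{wi}
N.~Wickramasekera.
\newblock A general regularity theory for stable codimension 1 integral varifolds.
\newblock {\em Annals of Math.}, 179:843--1007, 2014.

\end{thebibliography}

\end{document}
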